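\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\SDP}{\mathsf{SDP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\sq}{\sqsubseteq}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\inj}{\mathrm{inj}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Certifiable Approximation below $\sqrt n$\\ for Cubic Optimization over the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

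\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm that certifies the maximum of a homogeneous cubic polynomial over $\pmo^n$ within a factor $O(n^{1/2-c})$, for an absolute constant $c>0$. The best previous factor was $O(\sqrt{n/\log n})$, obtained by Khot and Naor in 2007 and made certifiable by Hsieh, Kothari, Pesenti and Trevisan. The same improvement follows for the advantage over a random assignment in Max-3XOR. For polynomials of any fixed degree $d\ge3$, we approximate the maximum absolute value within $O(n^{d/2-1-c})$.

The algorithm solves a constant-degree sum-of-squares relaxation with auxiliary variables that clip the gradient of the objective. Its analysis has two parts: 1) a dimension-free argument that extracts a true direction from a pseudo-distribution whose moment tensor has large Frobenius norm, and 2) a packing argument showing that this direction can be neither spread out nor sparse. Our constant $c$ is very small, and the algorithm outputs a certified value, not an assignment.
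\end{abstract}

\section{Introduction}

We study \emph{cubic optimization over the hypercube}: given a homogeneous multilinear polynomial $f$ of degree $3$, approximate $\max_{x\in\pmo^n}f(x)$. Up to constant factors, this is the problem of approximating the advantage over a random assignment in Max-3XOR, the cut norm of a $3$-tensor, or the classical bias of a three-player XOR game.

In degree two, semidefinite programming gives a constant factor for bilinear forms~\cite{AN06} and a logarithmic factor in general~\cite{CW04}. In degree three, the exponent of $n$ in the best known factor has not moved since the work of Khot and Naor~\cite{KN08}. They obtained $O(\sqrt{n/\log n})$ by guessing one of three groups of variables at random and applying Grothendieck's inequality to the other two. Hsieh, Kothari, Pesenti and Trevisan~\cite{HKPT24} matched this factor by rounding an SDP. Their algorithm is deterministic, certifies an upper bound on the optimum, and achieves $O(\sqrt{n/k})$ in time $2^{O(k)}\mathrm{poly}(n)$. That tradeoff needs time $\exp(n^{\Omega(1)})$ to save any power of $n$.

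Related problems have been studied on the unit sphere. There, the $O(\sqrt{n/k})$ bound for degree-$k$ sum-of-squares (SoS) is due to Bhattiprolu et al.~\cite{BGG+17}. Jeronimo, Wu and Xu~\cite{JWX26} recently gave a simpler proof of it. Hopkins and Tiegel~\cite{HT26} obtained polynomial improvements for the $2\to q$ norm of a matrix. These results do not apply to the hypercube.

The known lower bounds are far from $\sqrt n$. Unless NP has quasi-polynomial time algorithms, a factor $2^{(\log n)^{1-\varepsilon}}$ is impossible~\cite{HV04,KN08}. Random instances give an integrality gap of $\widetilde\Omega(n^{1/4})$ for the canonical constant-degree SoS relaxation (see~\cite{HKPT24}). Certificates that beat $\sqrt n$ are known when the signs of the coefficients are random~\cite{AGK21,GKM22}. To our knowledge, it was open whether the exponent $1/2$ can be lowered for worst-case instances.

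\subsection{Our results}

We show that it can.

\begin{theorem}[Informal, see Theorem~\ref{thm:main}]\label{thm:intro}
There are an absolute constant $c>0$ and a deterministic polynomial-time algorithm that, given a homogeneous multilinear cubic polynomial $f$ in $n$ variables, outputs a number $U$ with
\[
\max_{x\in\pmo^n}f(x)\;\le\;U\;\le\;O(n^{1/2-c})\cdot\max_{x\in\pmo^n}f(x).
\]
The first inequality is certified by a constant-degree SoS relaxation.
\end{theorem}

In particular, approximation within $n^{1/2-o(1)}$ is not NP-hard unless $\mathrm P=\mathrm{NP}$.

\paragraph{Application to 3XOR.} The \emph{advantage} of a weighted 3XOR instance is the largest satisfiable fraction of its weight, minus $1/2$. Each equation involves three distinct variables.

\begin{corollary}\label{cor:xor}
The advantage of a 3XOR instance on $n$ variables can be approximated within $O(n^{1/2-c})$ in deterministic polynomial time. In particular, for \emph{every} instance with advantage $o(n^{-1/2+c})$, we can certify that no assignment satisfies more than a $\frac12+o(1)$ fraction of the weight.
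\end{corollary}

The earlier algorithms give the second conclusion only for advantage $o(\sqrt{\log n/n})$.

\paragraph{Higher degree.} The improvement carries over to every fixed degree. The bound of~\cite{HKPT24} for degree $d$ is $O(n^{d/2-1})$.

\begin{theorem}\label{thm:high}
For every fixed $d\ge3$ and every polynomial $f$ of degree at most $d$, the quantity $\max_{x\in\pmo^n}|f(x)|$ can be approximated within $O(n^{d/2-1-c})$ in deterministic polynomial time.
\end{theorem}

\paragraph{What remains open.} Our proof gives $c=8\cdot10^{-12}$ and a very large constant SoS degree. We have not optimized either, and we do not come close to the exponent $1/4$. Our analysis proves that a good assignment exists but does not find it. For the search problem, $O(\sqrt{n/\log n})$ remains the best factor we know. Finally, our relaxation has auxiliary variables, and we do not prove the same bound for the canonical one.

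\subsection{Technical overview}

By decoupling, it suffices to treat a trilinear form $\sum_i x_i\xi_i$, where $\xi_i=y^\top T_iz$. Scale it so that its optimum is $1$. The certificate of~\cite{HKPT24} is, in essence, $\ip{x,\xi}\le\sqrt n\,\|\xi\|_2\le O(\sqrt n)$. We show that these two inequalities cannot both be nearly tight.

\paragraph{Finding a true direction.} Let $w$ be a vector of polynomials of norm at most $1$, and suppose that $\pE\ip{w,\xi}$ is nearly as large as a constant. A trace computation shows that the moment tensor $\pE\,w^{\otimes q}$ then has large Frobenius norm. For an actual distribution, this says that two independent samples are often correlated, so one sample is a fixed vector that correlates with $w$. A pseudo-distribution has no samples, and we need a substitute.

We take $q=p^2$ and arrange the $q$ tensor factors in a $p\times p$ grid. A moment tensor of large Frobenius norm is close to a short sum of products over the rows, and also to a short sum of products over the columns. So some product of rows has large overlap with some product of columns. A quantum de Finetti argument shows that this forces one of the rows to correlate with a rank-one tensor. This gives a unit vector $u\in\R^n$ for which $\pE\ip{u,w}^{2p}$ is large, with no loss depending on $n$.

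\paragraph{Clipping the gradient.} It is tempting to take $w=\xi$. If $u$ is spread out, then a large multiple of $u$ lies in the cube. Grothendieck's inequality then bounds $\ip{u,\xi}$, and we have a contradiction. But $u$ can be sparse. A single coordinate of $\xi$ can be as large as the optimum, and on the hypercube this contradicts nothing.

We therefore add variables $v$ that represent $\xi$ clipped to an interval $[-t,t]$, and take $w=v$. Clipping changes $\xi$ by $O(1/t)$ in $\ell_1$ norm. This still rules out any $u$ that is spread over many more than $t^{-2}$ coordinates. The bound $|v_i|\le t$ rules out any $u$ supported on many fewer than $t^{-2}$ coordinates. The two ranges just fail to meet, for every choice of $t$.

\paragraph{Small sets of variables.} To close the gap, we prove a polynomially improved bound for the part of the instance that involves a small fixed set $A$ of $x$-variables. After discarding a few coordinates, this part has small \emph{spectral} norm for every assignment to $A$. Otherwise we could pack many local solutions, on disjoint sets $A$, into a global solution of value greater than $1$. On this part of the instance, $y$ may therefore be treated as a point of the sphere, where sparse directions cause no trouble. A second use of the true-direction argument, now on the $y$ side, gives the improvement.

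\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and recalls standard facts. Section~\ref{sec:direction} extracts a true direction from pseudo-moments. Section~\ref{sec:regular} regularizes the instance. Section~\ref{sec:clip} states and analyzes the relaxation, and deduces Theorem~\ref{thm:intro} and Corollary~\ref{cor:xor}. Appendix~\ref{sec:high} proves Theorem~\ref{thm:high}.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_{\rm op}$ for the spectral norm. The vector $v_A$ agrees with $v$ on $A$ and is zero elsewhere. For matrices $N_1,N_2,\dots$ and a vector $u$, we write $N_u=\sum_iu_iN_i$. For a $d$-tensor $T$, let
\[
\OPT(T)=\max_{x^{(1)},\dots,x^{(d)}\in\pmo^n}\ip{T,x^{(1)}\otimes\dots\otimes x^{(d)}}.
\]
By multilinearity, this is also the maximum absolute value over $([-1,1]^n)^d$.

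\subsection{Sum-of-Squares SDPs}

See~\cite{FKP19} for background. Let $\cA$ be a system of Boolean axioms $x_i^2=1$ on some of the variables, together with inequalities $g\ge0$. A \emph{degree-$D$ pseudo-distribution satisfying $\cA$} is a linear functional $\pE$ on polynomials of degree at most $D$ with the following properties. It respects the Boolean axioms, $\pE1=1$, and $\pE[h^2]\ge0$ and $\pE[gh^2]\ge0$ for each inequality $g\ge0$ in $\cA$, whenever the degrees allow.

We write $f\sq g$ if $\pE f\le\pE g$ for every pseudo-distribution satisfying $\cA$ of degree at least some constant. This constant never depends on $n$, on the instance, or on the vectors and sets in the statement. All polynomials below have constant degree. If $g-f$ is a sum of squares, then $f\sq g$. In particular, $\ip{a,b}^2\sq\|a\|^2\|b\|^2$ for vectors of polynomials $a,b$. We also use the Cauchy--Schwarz inequality $(\pE\ip{a,b})^2\le\pE\|a\|^2\cdot\pE\|b\|^2$ freely.

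\begin{fact}[Reweighting]\label{fact:rew}
Let $B>0$ be a number.
\begin{enumerate}
\item If $f\sq g$ and $s$ is a sum of squares, then $sf\sq sg$.
\item If $f$ is a sum of squares and $f\sq B$, then $f^j\sq B^j$ for each fixed $j$.
\item If $f\sq B$ and $-f\sq B$, then $f^2\sq B^2$.
\end{enumerate}
\end{fact}

\begin{proof}
For the first item we may take $s=h^2$. If $\pE h^2>0$, then $r\mapsto\pE[h^2r]/\pE[h^2]$ is a pseudo-distribution satisfying $\cA$, and we apply the hypothesis to it. If $\pE h^2=0$, then $\pE[h^2(g-f)]=0$ by Cauchy--Schwarz. The second item follows by induction. The third follows from the identity $2B(B^2-f^2)=(B-f)(B+f)^2+(B+f)(B-f)^2$.
\end{proof}

\subsection{Grothendieck's and Khintchine's inequalities}

\begin{fact}[Grothendieck; see~\cite{AN06,Pis12}]\label{fact:groth}
Let $B$ be a real matrix with $|a^\top Bb|\le1$ for all sign vectors $a,b$.
\begin{enumerate}
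\item For all vectors $Y_j,Z_l$ in a real Hilbert space, $\sum_{j,l}B_{jl}\ip{Y_j,Z_l}\le2\max_j\|Y_j\|\max_l\|Z_l\|$.
\item There are strictly positive probability vectors $\beta,\gamma$ with $\|\diag(\beta)^{-1/2}B\diag(\gamma)^{-1/2}\|_{\rm op}\le2$.
\end{enumerate}
\end{fact}

Strict positivity is available because Grothendieck's constant is less than $2$. The first item applies to pseudo-moments $\pE[a_jb_l]$, since these are inner products.

\begin{fact}[Khintchine~\cite{Sza76}]\label{fact:khin}
For $h$ uniform in $\pmo^n$ and $u\in\R^n$, we have $\|u\|^2\le2(\E|\ip{h,u}|)^2$.
\end{fact}

\subsection{Decoupling}

\begin{fact}[\cite{KN08,HKPT24}]\label{fact:dec}
Let $f(x)=\ip{T,x^{\otimes d}}$ be a multilinear homogeneous polynomial, with $T$ symmetric. Then
\[
\frac{d!}{d^d}\,\OPT(T)\le\max_{x\in\pmo^n}|f(x)|\le\OPT(T).
\]
If $d$ is odd, then $\max|f|=\max f$.
\end{fact}

\section{Finding a true direction from pseudo-moments}\label{sec:direction}

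This section proves the following theorem. It bounds a trilinear form in terms of the largest correlation of one argument with a fixed unit vector.

\begin{theorem}\label{thm:euclid}
Fix a power of two $p\ge2$. Let $N_1,\dots,N_n$ be real $d_1\times d_2$ matrices with
\begin{equation}\label{eq:flat}
\sum_iN_iN_i^\top\preceq\sigma^2I,\qquad\sum_iN_i^\top N_i\preceq\sigma^2I.
\end{equation}
Let $a,b,w$ be vectors of polynomials with $\|a\|^2\sq1$, $\|b\|^2\sq1$ and $\|w\|^2\sq W^2$, where $W\ge1$. Suppose that $\ip{u,w}^2\sq\mu^2$ for every unit vector $u\in\R^n$. Then
\[
a^\top N_w\,b\;\sq\;C_p\,W\sigma\,d_1^{1/p^2}\mu^{1/(5p)},
\]
where $C_p$ depends only on $p$.
\end{theorem}

\subsection{Rows against columns}

For $R\in(\C^n)^{\otimes p}$, let $\|R\|_\inj$ be the maximum of $|\ip{R,u_1\otimes\dots\otimes u_p}|$ over complex unit vectors $u_1,\dots,u_p$. Our first lemma says that contracting $R$ against random factors of a large tensor does no better than contracting it against a product. It is a de Finetti-type statement, and the measurement argument is in the style of Brand\~ao and Harrow~\cite{BH16}.

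\begin{lemma}\label{lem:definetti}
Let $R\in(\C^n)^{\otimes p}$ and $\Psi\in(\C^n)^{\otimes pm}$ be unit vectors, with the factors of $\Psi$ labelled by $[p]\times[m]$. For $\mathbf j\in[m]^p$, let $\Psi_{\mathbf j}$ be the contraction of $\overline R$ with the factors $(1,j_1),\dots,(p,j_p)$ of $\Psi$. Then $\|\Psi_{\mathbf j}\|\le1$, and for uniform $\mathbf j$,
\[
\E_{\mathbf j}\big(\|\Psi_{\mathbf j}\|^2-\|R\|_\inj^2\big)_+\le C_{n,p}/\sqrt m,
\]
where $C_{n,p}$ depends only on $n$ and $p$.
\end{lemma}

\begin{proof}
We have $\|\Psi_{\mathbf j}\|^2=\ip{R,\rho_{\mathbf j}R}\le1$, where $\rho_{\mathbf j}$ is the partial trace of $\Psi\Psi^*$ onto the chosen factors.

Fix finitely many positive semidefinite $n\times n$ matrices $E_s$ that sum to $I$ and span the Hermitian matrices. Choose Hermitian matrices $F_s$ such that $\sum_s\Tr(E_s\rho)F_s=\rho$ for all $\rho$. Measure every factor of $\Psi$: that is, draw outcomes $(s_r)_{r\in[p]\times[m]}$ with probability $\ip{\Psi,\bigotimes_rE_{s_r}\Psi}$. Put $\hat\rho_r=F_{s_r}$. Then
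\[
\E\big[\hat\rho_{(1,j_1)}\otimes\dots\otimes\hat\rho_{(p,j_p)}\big]=\rho_{\mathbf j}.
\]

Order the factors arbitrarily. Given the earlier outcomes, $s_r$ has law $s\mapsto\Tr(E_s\sigma_r)$ for a density matrix $\sigma_r$ determined by those outcomes. So $\sigma_r$ is the conditional expectation of $\hat\rho_r$. The matrices $\Delta_r=\hat\rho_r-\sigma_r$ are therefore martingale differences, with norms bounded in terms of $n$.

Let $\chi_{\mathbf j}$ be the deterministic indicator of $\|\Psi_{\mathbf j}\|>\|R\|_\inj$. Consider
\[
\E_{\mathbf j}\,\chi_{\mathbf j}\|\Psi_{\mathbf j}\|^2=\E\,\E_{\mathbf j}\,\chi_{\mathbf j}\Big\langle R,\bigotimes_{b=1}^p\hat\rho_{(b,j_b)}R\Big\rangle,
\]
and replace $\hat\rho$ by $\sigma$ in one position $b$ at a time. Fix all entries of $\mathbf j$ except $j_b$. The error of one replacement is at most a constant depending on $n,p$ times
\[
\E\Big\|\frac1m\sum_{j_b=1}^m\chi_{\mathbf j}\Delta_{(b,j_b)}\Big\|_F.
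\]
This is $O_n(m^{-1/2})$, because martingale differences are orthogonal. After all $p$ replacements, the inner product is $\ip{R,\bigotimes_b\sigma_{(b,j_b)}R}\le\|R\|_\inj^2$. Hence $\E_{\mathbf j}\chi_{\mathbf j}(\|\Psi_{\mathbf j}\|^2-\|R\|_\inj^2)\le C_{n,p}/\sqrt m$.
\end{proof}

The dependence on $n$ disappears when we take many copies. The injective norm is not multiplicative when tensors are stacked side by side~\cite{ZCH10}. The next lemma is a weak form of multiplicativity, in the sense studied by Montanaro~\cite{Mon13}. Its first step, projecting copies onto symmetric subspaces, is standard~\cite{HM13,WRG+26}.

\begin{lemma}[Grid inequality]\label{lem:grid}
Arrange the factors of $(\C^n)^{\otimes p^2}$ in a $p\times p$ grid. Let $R=R_1\otimes\dots\otimes R_p$ be a product of unit vectors on the rows, and let $\Phi=\phi_1\otimes\dots\otimes\phi_p$ be a product of unit vectors on the columns. Then
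\[
|\ip{R,\Phi}|^2\le\prod_{a=1}^p\|R_a\|_\inj.
\]
\end{lemma}

\begin{proof}
Take $r$ copies of the grid. For $\pi=(\pi_1,\dots,\pi_p)\in S_r^p$, let $U_\pi$ permute the $r$ copies of column $b$ according to $\pi_b$, for each $b$. The average $\E_\pi U_\pi$ is an orthogonal projection that fixes $\Phi^{\otimes r}$. Also, $U_\pi$ acts on each row separately. Hence
\begin{equation}\label{eq:sym}
|\ip{R,\Phi}|^{2r}\le\ip{R^{\otimes r},\E_\pi U_\pi R^{\otimes r}}\le\E_\pi\prod_{a=1}^p\big|\ip{R_a^{\otimes r},U_\pi R_a^{\otimes r}}\big|.
\end{equation}

We compute the $a$-th inner product in $r$ steps. Start from the unit vector $R_a^{\otimes r}$, whose factors are labelled by $[p]\times[r]$. At step $\ell$, contract $\overline{R_a}$ with the factors $(1,\pi_1(\ell)),\dots,(p,\pi_p(\ell))$. Given the earlier steps, these factors are uniform and independent among the $m=r-\ell+1$ that remain in each column.

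Let $\lambda_a\in[0,1]$ be the ratio by which this step shrinks the norm of the $a$-th vector, with $\lambda_a=0$ if that vector is already zero. Put $\theta_a=\|R_a\|_\inj\le1$. Then
\[
\prod_a\lambda_a\le\prod_a\theta_a+\sum_a(\lambda_a-\theta_a)_+\le\prod_a\theta_a+\sum_a\sqrt{(\lambda_a^2-\theta_a^2)_+}.
\]
By Lemma~\ref{lem:definetti}, the conditional expectation of $\prod_a\lambda_a$ is at most $\prod_a\theta_a+p\,C_{n,p}^{1/2}m^{-1/4}$. So the right side of~\eqref{eq:sym} is at most
\[
\prod_{m=1}^r\Big(\prod_a\theta_a+p\,C_{n,p}^{1/2}m^{-1/4}\Big).
\]
Take $r$-th roots and let $r\to\infty$.
\end{proof}

\subsection{Moment tensors of large Frobenius norm}

The maximizer of $u\mapsto\pE\ip{u,w}^{2p}$ is the rounding object of~\cite{JWX26}, and reweighting by such powers goes back to~\cite{BKS17}. We bound this maximum from below, with no dependence on the dimension.

\begin{lemma}\label{lem:direction}
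Let $p\ge2$, let $w$ be a vector of $n$ polynomials, and let $\pE$ have degree at least $2p^2\deg w$. Suppose that $\pE\|w\|^{2j}\le1$ for all $j\le p^2$, and that $\pE\ip{u,w}^{2p}\le\mu^{2p}$ for every unit $u\in\R^n$. Then
\[
\big\|\pE\,w^{\otimes p^2}\big\|_F\le C_p\,\mu^{p/5}.
\]
\end{lemma}

\begin{proof}
Let $X=\pE\,w^{\otimes p^2}$ and $\kappa=\|X\|_F$, and assume $\kappa>0$. The matrix $\rho=\pE[w^{\otimes p}(w^{\otimes p})^\top]$ is positive semidefinite with trace at most $1$. Set $\tau=\kappa^2/(16p)$. Let $\Pi$ project onto the eigenvectors of $\rho$ with eigenvalue at least $\tau$, so that $\Pi$ has rank at most $1/\tau$.

\emph{The eigenvectors have small injective norm.} Let $f$ be a real unit eigenvector with eigenvalue $\lambda\ge\tau$. Then $f=\lambda^{-1}\pE[\ip{f,w^{\otimes p}}w^{\otimes p}]$ is a symmetric tensor. By Cauchy--Schwarz, $|\ip{f,u^{\otimes p}}|\le\lambda^{-1/2}\mu^p$ for every real unit $u$. Polarization loses a factor $p^p/p!\le e^p$, and splitting complex vectors into real and imaginary parts loses $2^p$. So
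\begin{equation}\label{eq:eig}
\|f\|_\inj\le(2e)^p\tau^{-1/2}\mu^p.
\end{equation}

\emph{Projecting $X$ loses little.} For $J\in[n]^{p^2-p}$, write $w_J$ for the corresponding product of entries of $w$. If $g$ is a unit vector with $\Pi g=0$, then $(\pE[\ip{g,w^{\otimes p}}w_J])^2\le\tau\,\pE w_J^2$. Therefore, applying $I-\Pi$ to any $p$ factors of $X$ gives a tensor of squared norm
\[
\sum_J\big\|(I-\Pi)\pE[w^{\otimes p}w_J]\big\|^2\le\tau\sum_J\pE w_J^2\le\tau.
\]
Arrange the factors of $X$ in a grid. Let $X_{\rm row}$ be obtained by applying $\Pi$ to every row, and $X_{\rm col}$ by applying it to every column. Both are orthogonal projections of $X$, at squared distance at most $p\tau=\kappa^2/16$ from it. Hence
\[
\ip{X_{\rm row},X_{\rm col}}=\|X_{\rm col}\|_F^2-\ip{X-X_{\rm row},X_{\rm col}}\ge\tfrac{15}{16}\kappa^2-\tfrac14\kappa^2\ge\tfrac12\kappa^2.
\]

\emph{Comparing rows and columns.} Expand $X_{\rm row}$ in row products of eigenvectors of $\rho$. There are at most $\tau^{-p}$ orthonormal terms, so the coefficients have $\ell_1$ norm at most $\kappa\tau^{-p/2}$. The same holds for $X_{\rm col}$ and column products. Lemma~\ref{lem:grid} and~\eqref{eq:eig} give
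\[
\tfrac12\kappa^2\le\kappa^2\tau^{-p}\big((2e)^p\tau^{-1/2}\mu^p\big)^{p/2}.
\]
Thus $\tau^{5/2}\le2(2e)^p\mu^p$. Substituting $\tau=\kappa^2/(16p)$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:euclid}}

\begin{proof}
After dividing $w$ by $W$, we may assume $W=1$. Let $q=p^2$ and $B=N_wN_w^\top$. Fix a pseudo-distribution of sufficiently large constant degree. Cauchy--Schwarz gives
\[
(\pE\,a^\top N_wb)^2\le\pE\,a^\top Ba,\qquad(\pE\,a^\top B^ja)^2\le\pE\,a^\top B^{2j}a.
\]
Since $q$ is a power of two, these inequalities and Fact~\ref{fact:rew} give
\[
(\pE\,a^\top N_wb)^q\le\pE\|B^{q/4}a\|^2\le\pE\|B^{q/4}\|_F^2=\pE\Tr B^{q/2}=\ip{Z,\pE\,w^{\otimes q}},
\]
where $Z_{i_1\dots i_q}=\Tr(N_{i_1}N_{i_2}^\top\cdots N_{i_{q-1}}N_{i_q}^\top)$. Summing over one index at a time and using~\eqref{eq:flat},
\[
\|Z\|_F^2\le d_1\sum_{i_1,\dots,i_q}\|N_{i_1}N_{i_2}^\top\cdots N_{i_q}^\top\|_F^2\le d_1^2\sigma^{2q}.
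\]
Therefore $\pE\,a^\top N_wb\le\sigma d_1^{1/q}\|\pE\,w^{\otimes q}\|_F^{1/q}$. The hypotheses of Lemma~\ref{lem:direction} hold by Fact~\ref{fact:rew}, and that lemma completes the proof.
\end{proof}

\section{Regularizing the instance}\label{sec:regular}

Throughout this section, $T$ is a $3$-tensor with $\OPT(T)=1$ and slices $T_i=(T_{ijl})_{j,l}$. The weights and sets that we construct are used only in the analysis. The algorithm never computes them.

\subsection{Weights}

\begin{lemma}\label{lem:weights}
There are strictly positive probability vectors $\alpha,\beta,\gamma$ on $[n]$ such that the matrices $M_i=\diag(\beta)^{-1/2}T_i\diag(\gamma)^{-1/2}$ satisfy
\[
\sum_iM_iM_i^\top\preceq32I,\qquad\sum_iM_i^\top M_i\preceq32I,\qquad\|M_u\|_F^2\le32n\sum_i\alpha_iu_i^2\quad\text{for all }u\in\R^n.
\]
\end{lemma}

\begin{proof}
For each $h\in\pmo^n$, let $\beta^h,\gamma^h$ be the weights that Fact~\ref{fact:groth} gives for $T_h$. Let $\beta'$ and $\gamma'$ be their averages over uniform $h$. For $a\in\R^n$ and $l\in[n]$, Fact~\ref{fact:khin} and Cauchy--Schwarz give
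\[
\sum_i(T_i^\top a)_l^2\le2\big(\E_h|(T_h^\top a)_l|\big)^2\le2\gamma'_l\,\E_h\big[(T_h^\top a)_l^2/\gamma_l^h\big].
\]
For each $h$ we have $\sum_l(T_h^\top a)_l^2/\gamma^h_l\le4\sum_j\beta^h_ja_j^2$. Dividing by $\gamma'_l$ and summing over $l$ gives the first inequality below. The second is symmetric.
\[
\sum_{i,l}\frac{(T_i^\top a)_l^2}{\gamma'_l}\le8\sum_j\beta'_ja_j^2,\qquad\sum_{i,j}\frac{(T_ib)_j^2}{\beta'_j}\le8\sum_l\gamma'_lb_l^2.
\]
The same argument, with the first two indices of $T$ exchanged, gives probability vectors $\alpha,\gamma''$ with $\sum_{j,l}(T_u)_{jl}^2/\gamma''_l\le8\sum_i\alpha_iu_i^2$. Now take $\beta_j=(\beta'_j+1/n)/2$ and $\gamma_l=(\gamma'_l+\gamma''_l)/2$.
\end{proof}

\subsection{Packing local solutions}

We fix the parameters
\[
k=\lceil n^{1/4}\rceil,\qquad K=n^{1/4000}.
\]
The next lemma controls every small set of slices in spectral norm.

\begin{lemma}\label{lem:packing}
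There is a set $G\subseteq[n]$ with $n-|G|=O(n/K)$ and the following property. For every $A\subseteq G$ with $|A|\le k$, there are coordinate projections $P,Q$ such that:
\begin{enumerate}
\item the coordinates deleted by $P$ have $\beta$-mass at most $2/K$, and those deleted by $Q$ have $\gamma$-mass at most $2/K$;
\item $\|M_u\|_F^2\le32K\|u\|^2$ for every $u$ supported on $A$;
\item $\|PM_uQ\|_{\rm op}\le4K$ for every $u\in[-1,1]^n$ supported on $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L^2=32K^2k^2$ and $S=\lceil L^2\rceil$. A \emph{local solution} is a triple $(u,a,b)$ such that:
\begin{itemize}
\item $u\in[-1,1]^n$ has at most $k$ nonzero entries;
\item $a,b$ are unit vectors with $a_j^2\le L^2\beta_j$ and $b_l^2\le L^2\gamma_l$ for all $j,l$;
\item $a^\top M_ub>4K$.
\end{itemize}
We choose local solutions $(u_s,a_s,b_s)$ greedily, for at most $S$ rounds. At any stage, the triples chosen so far define three blocked sets:
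\[
B_x=\bigcup_s\operatorname{supp}u_s,\qquad B_y=\Big\{j:\sum_sa_{s,j}^2>KS\beta_j\Big\},\qquad B_z=\Big\{l:\sum_sb_{s,l}^2>KS\gamma_l\Big\}.
\]
In each round we choose a local solution whose three vectors vanish on $B_x,B_y,B_z$ respectively. We stop if there is none. At all times $|B_x|\le kS$, $\beta(B_y)\le1/K$ and $\gamma(B_z)\le1/K$.

\emph{The process stops before completing $S$ rounds.} Suppose not. A coordinate is used only while it is unblocked, and $L^2\le KS$. So in the end $\sum_sa_{s,j}^2\le2KS\beta_j$ for all $j$, and likewise for the $b_s$. For $\epsilon\in\pmo^S$, the vector $x=\sum_s\epsilon_su_s$ lies in $[-1,1]^n$, because the supports are disjoint. Apply Fact~\ref{fact:groth} to $T_x$ and the vectors
\[
Y_j=(a_{s,j}/\sqrt{\beta_j})_{s\le S},\qquad Z_l=(\epsilon_sb_{s,l}/\sqrt{\gamma_l})_{s\le S}.
\]
This gives $\sum_s\epsilon_sa_s^\top M_xb_s\le4KS$. Averaging over $\epsilon$ gives $\sum_sa_s^\top M_{u_s}b_s\le4KS$, a contradiction.

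\emph{The set $G$.} Take the final blocked sets, and let $G=\{i\notin B_x:\alpha_i\le K/n\}$. Its complement has size at most $n/K+kS=O(n/K)$, since $kS=O(K^2k^3)=O(n^{3/4+1/2000})$. The second item now follows from Lemma~\ref{lem:weights}.

\emph{The projections.} Given $A$, let $P$ delete $B_y$ together with
\[
J=\Big\{j:\sum_{i\in A}\|M_i^\top e_j\|^2>32K^2k\,\beta_j\Big\}.
\]
Since $\sum_{i\in A}\|M_i\|_F^2\le32Kk$, we have $\beta(J)\le1/K$. Define $Q$ in the same way, using $B_z$ and the columns of the $M_i$. This gives the first item.

For the third item, suppose that $PM_uQ$ has a singular value $\lambda>4K\ge1$, with unit singular vectors $a=Pa$ and $b=Qb$. For each coordinate $j$ kept by $P$,
\[
a_j^2=\lambda^{-2}(e_j^\top M_ub)^2\le k\sum_{i\in A}\|M_i^\top e_j\|^2\le L^2\beta_j.
\]
The same holds for $b$. So $(u,a,b)$ is a local solution that avoids the blocked sets, which contradicts the stopping rule.
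\end{proof}

\section{The clipped relaxation}\label{sec:clip}

Let $T$ be a $3$-tensor and $t>0$. Write $\xi_i=y^\top T_iz$. The system $\cA_t$ has Boolean variables $x,y,z\in\pmo^n$, real variables $v\in\R^n$, and the following axioms for each $i\in[n]$:
\begin{align}
v_i^2&\le t^2,\label{ax:1}\\
v_i^2&\le v_i\xi_i+t^2/n^2,\label{ax:2}\\
\pm(\xi_i-v_i)&\le\xi_i^2/t+t/n.\label{ax:3}
\end{align}
The additive terms $t^2/n^2$ and $t/n$ are there only to make the SDP strictly feasible. Let $\SDP_{t,D}(T)$ be the maximum of $\pE\ip{x,\xi}$ over degree-$D$ pseudo-distributions satisfying $\cA_t$.

\begin{theorem}\label{thm:main}
Let $c=8\cdot10^{-12}$ and $t_0=K^{1/6}/\sqrt k$. There is an absolute constant $D$, which we take to be even, such that the following holds for every nonzero $T\in\R^{n\times n\times n}$.
\begin{enumerate}
\item For every $t>0$, we have $\SDP_{t,D}(T)\ge\OPT(T)$.
\item If $t_0\le t/\OPT(T)\le2t_0$, then $\SDP_{t,D}(T)\le O(n^{1/2-c})\cdot\OPT(T)$.
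\end{enumerate}
Consequently, Algorithm~\ref{alg} runs in polynomial time and approximates $\OPT(T)$ within $O(n^{1/2-c})$.
\end{theorem}

\begin{mdframed}
\begin{algorithm}[Certification]\label{alg}\mbox{}
\begin{description}
\item[Input:] A nonzero rational $3$-tensor $T$, scaled so that $\max|T_{ijl}|=1$.
\item[Output:] A certified upper bound on $\OPT(T)$.
\item[Operation:] For each power of two $t\in[1/n,2n^3]$, compute an upper bound on $\SDP_{t,D}(T)$ with additive error at most $1$. Output the smallest bound.
\end{description}
\end{algorithm}
\end{mdframed}

In Sections~\ref{sec:basic} and~\ref{sec:small} we assume that $\OPT(T)=1$ and $t\in[t_0,2t_0]$. In particular $t\le2$. The relation $\sq$ refers to $\cA_t$, and we use the notation of Section~\ref{sec:regular}. Put $\hat y_j=\sqrt{\beta_j}\,y_j$ and $\hat z_l=\sqrt{\gamma_l}\,z_l$. Modulo the Boolean axioms,
\[
\|\hat y\|^2=\|\hat z\|^2=1,\qquad\xi_i=\hat y^\top M_i\hat z.
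\]

\subsection{Consequences of the axioms}\label{sec:basic}

\begin{lemma}\label{lem:basic}
We have $\|v\|^2\sq40$ and $\ip{x,\xi-v}\sq36/t$. Moreover, $\ip{u,v}^2\sq(40/t)^2$ for every fixed $u\in[-1,1]^n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:weights}, $\|\xi\|^2\sq\sum_i\|M_i^\top\hat y\|^2\sq32$. Axiom~\eqref{ax:2} and $2v_i\xi_i\sq v_i^2+\xi_i^2$ give $\|v\|^2\sq\|\xi\|^2+2t^2/n\sq40$.

The polynomials $(1\pm x_i)/2$ are squares modulo the Boolean axioms. Multiplying the two cases of~\eqref{ax:3} by them and adding gives $x_i(\xi_i-v_i)\sq\xi_i^2/t+t/n$. Summing over $i$ gives $\ip{x,\xi-v}\sq32/t+t\le36/t$.

For fixed $u\in[-1,1]^n$, the same axiom gives $\pm\ip{u,\xi-v}\sq36/t$. Fact~\ref{fact:groth} applied to $T_u$ gives $\pm\ip{u,\xi}\sq2\le4/t$. Now use the third item of Fact~\ref{fact:rew}.
\end{proof}

\subsection{Small sets and arbitrary directions}\label{sec:small}

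Combining~\eqref{ax:1}, \eqref{ax:2} and Cauchy--Schwarz bounds $\|v_A\|^2$ by $O(t\sqrt k)$ when $|A|\le k$. The key step is to gain a factor $\sqrt K$ over this bound.

\begin{lemma}\label{lem:small}
For every $A\subseteq G$ with $|A|\le k$, we have $\|v_A\|^2\sq O(t\sqrt{k/K})$.
\end{lemma}

\begin{proof}
Let $a=(v_i/(t\sqrt k))_{i\in A}$. By~\eqref{ax:1}, $a_i^2\sq1/k$ and $\|a\|^2\sq1$. By~\eqref{ax:2},
\[
\|v_A\|^2\sq t\sqrt k\cdot\hat y^\top M_a\hat z+kt^2/n^2.
\]
So it suffices to prove $\hat y^\top M_a\hat z\sq O(K^{-1/2})$. Take $P,Q$ from Lemma~\ref{lem:packing}, and write
\[
M_a=PM_aQ+(I-P)M_a+PM_a(I-Q).
\]

\emph{The deleted coordinates.} By Cauchy--Schwarz and Lemma~\ref{lem:weights},
\[
\big(\pE\,\hat y^\top(I-P)M_a\hat z\big)^2\le\pE\sum_{i\in A}\|M_i^\top(I-P)\hat y\|^2\le32\,\pE\|(I-P)\hat y\|^2\le64/K.
\]
The term $PM_a(I-Q)$ is bounded in the same way, using $\sum_iM_i^\top M_i\preceq32I$.

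\emph{The main term.} Let $\eta=PM_aQ\hat z$. Since $(\pE\ip{\hat y,\eta})^2\le\pE\|\eta\|^2$, it remains to prove $\|\eta\|^2\sq O(1/K)$. Define matrices $N_1,\dots,N_n\in\R^{A\times[n]}$ by $(N_j)_{il}=(PM_iQ)_{jl}$. Then
\[
\|\eta\|^2=a^\top N_\eta\,\hat z.
\]
We check the hypotheses of Theorem~\ref{thm:euclid} with $w=\eta$.
\begin{itemize}
\item For $u\in\R^A$, we have $\sum_j\|N_j^\top u\|^2=\|PM_uQ\|_F^2\le32K\|u\|^2$. For $b\in\R^n$, we have $\sum_j\|N_jb\|^2=\sum_{i\in A}\|PM_iQb\|^2\le32\|b\|^2$. So~\eqref{eq:flat} holds with $\sigma^2=32K$, and $d_1\le k$.
\item We have $\|\eta\|^2\sq\|a\|^2\sum_{i\in A}\|PM_iQ\hat z\|^2\sq32$.
\item Fix a unit vector $r\in\R^n$, and put $g_i=QM_i^\top Pr$. Then $\ip{r,\eta}^2\sq\|\sum_{i\in A}a_ig_i\|^2$. By the third item of Lemma~\ref{lem:packing}, $\|\sum_iu_ig_i\|\le4K$ for all $u\in[-1,1]^A$. So the Gram matrix of the $g_i$ has bilinear value at most $16K^2$ on sign vectors. Since $a_i^2\sq1/k$, Fact~\ref{fact:groth} gives $\ip{r,\eta}^2\sq32K^2/k$.
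\end{itemize}
Theorem~\ref{thm:euclid} with $p=32$ now gives
\[
\|\eta\|^2\sq O\Big(K^{1/2}\,k^{1/1024}\,(K/\sqrt k)^{1/160}\Big)=O\Big(\frac1K\cdot K^{3/2+1/160}\,k^{1/1024-1/320}\Big).
\]
We have $K\le k^{1/1000}$ and $\frac1{1000}(\frac32+\frac1{160})<\frac1{320}-\frac1{1024}$. So the right side is $O(1/K)$.
\end{proof}

With this gain, the bounds for sparse and for spread directions overlap.

\begin{lemma}\label{lem:all}
For every unit vector $u\in\R^n$, we have $\ip{u,v_G}^2\sq O(K^{-1/3})$.
\end{lemma}

\begin{proof}
We may assume that $u$ is supported on $G$ and has norm at most $1$. Let $A$ index its $k$ entries of largest absolute value in $G$, or let $A=G$ if $|G|<k$. Put $u'=u-u_A$, so that $\|u'\|_\infty\le k^{-1/2}$. By Lemmas~\ref{lem:small} and~\ref{lem:basic},
\[
\ip{u,v}^2\sq2\|v_A\|^2+2\ip{u',v}^2\sq O\Big(\frac{t\sqrt k}{\sqrt K}+\frac1{t^2k}\Big).
\]
Since $t\sqrt k=\Theta(K^{1/6})$, both terms are $O(K^{-1/3})$.
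\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
\textbf{The SDP is a relaxation.} Fix $x,y,z\in\pmo^n$, and let $v_i^0$ be the point of $[-t/2,t/2]$ closest to $\xi_i$. Then $|\xi_i-v_i^0|\le\xi_i^2/(2t)$. Also, either $\xi_i=v_i^0$, or $|v_i^0|=t/2$ and $\xi_i-v_i^0$ has the sign of $v_i^0$. It follows that every $v$ with $\|v-v^0\|_\infty\le t/(4n^2)$ satisfies
\[
|v_i|\le\frac{3t}4,\qquad v_i(\xi_i-v_i)\ge-\frac{t^2}{4n^2},\qquad|\xi_i-v_i|\le\frac{\xi_i^2}{2t}+\frac t{4n^2}.
\]
So all the axioms hold with slack. In particular, $\SDP_{t,D}(T)\ge\OPT(T)$.

\textbf{Approximation factor.} Scaling $T$, $t$ and $v$ together preserves the axioms, so we may assume $\OPT(T)=1$ and $t\in[t_0,2t_0]$. By~\eqref{ax:2},
\[
\|v_G\|^2\sq\hat y^\top M_{v_G}\hat z+t^2/n.
\]
Apply Theorem~\ref{thm:euclid} to the matrices $M_i$, with $w=v_G$ and $p=2^{18}$. Lemmas~\ref{lem:weights}, \ref{lem:basic} and~\ref{lem:all} allow $\sigma^2=32$, $W^2=40$ and $\mu=O(K^{-1/6})=O(n^{-1/24000})$. Hence
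\[
\|v_G\|^2\sq O\big(n^{1/p^2-1/(120000p)}\big)+4/n\le O(n^{-2c}),
\]
because $\frac1{120000p}-\frac1{p^2}>1.7\cdot10^{-11}$.

We have used finitely many relations $\sq$, each valid from some absolute constant degree on. Let $D$ be an even number exceeding all these degrees. For every degree-$D$ pseudo-distribution satisfying $\cA_t$, Lemma~\ref{lem:basic} and Cauchy--Schwarz give
\begin{align*}
\pE\ip{x,\xi}&=\pE\ip{x,\xi-v}+\pE\ip{x,v_{[n]\setminus G}}+\pE\ip{x,v_G}\\
&\le\frac{36}t+\sqrt{40(n-|G|)}+\sqrt{n\,\pE\|v_G\|^2}\\
&=O\big(n^{1/8}+\sqrt{n/K}+n^{1/2-c}\big)=O(n^{1/2-c}).
\end{align*}

\textbf{The algorithm.} When $\max|T_{ijl}|=1$, we have $1\le\OPT(T)\le n^3$. Also $1/n\le t_0\le1$. So one of the $O(\log n)$ values of $t$ that the algorithm tries lies in $[t_0\OPT(T),2t_0\OPT(T)]$, and the additive error is at most $\OPT(T)$.

Each SDP has polynomial size, and its feasible moments are polynomially bounded by~\eqref{ax:1}. It is also strictly feasible. Indeed, take $x,y,z$ uniform, and $v$ uniform in the box around $v^0$ described above. Index the moment and localizing matrices by monomials that are multilinear in $x,y,z$. Since $D$ is constant, their least eigenvalues under this distribution are at least $n^{-O(1)}$. The ellipsoid method therefore solves each SDP to the required accuracy in polynomial time, and a dual solution certifies the upper bound.
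\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro} and Corollary~\ref{cor:xor}]
Write $f(x)=\ip{T,x^{\otimes3}}$ with $T$ symmetric. Fact~\ref{fact:dec} gives $\frac29\OPT(T)\le\max f\le\OPT(T)$, so Algorithm~\ref{alg} proves Theorem~\ref{thm:intro}.

Consider a 3XOR instance with equations $x_ix_jx_l=b_e$ and weights $w_e$ summing to $1$. An assignment $x$ satisfies weight $\frac12+\frac12f(x)$, where $f(x)=\sum_ew_eb_ex_ix_jx_l$. So the advantage is $\frac12\max f$, and Corollary~\ref{cor:xor} follows.
\end{proof}

\appendix
\section{Optimizing higher-degree polynomials}\label{sec:high}

We lower the degree one step at a time, using the pairwise independence argument of~\cite[Appendix A]{HKPT24}.

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $H\subseteq\pmo^n$ consist of the rows of a Sylvester--Hadamard matrix of order between $n$ and $2n$, truncated to $n$ columns. Then $\E_{h\in H}hh^\top=I$, so every $\xi\in\R^n$ satisfies
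\[
\|\xi\|_1\le\sqrt n\,\|\xi\|\le\sqrt n\max_{h\in H}|\ip{h,\xi}|.
\]
For a $j$-tensor $T$, let $T_h$ be its contraction with $h$ in the first index. It follows that
\[
\max_{h\in H}\OPT(T_h)\le\OPT(T)\le\sqrt n\max_{h\in H}\OPT(T_h).
\]
Applying this $j-3$ times and then running Algorithm~\ref{alg} approximates $\OPT(T)$ within $O(n^{j/2-1-c})$, for each fixed $j\ge3$. For $j=2$, Grothendieck's inequality gives a constant factor. For $j\le1$, the value can be computed exactly.

Now let $f$ have degree at most $d$. We may assume that it is multilinear. Write $f=\sum_{j\le d}f_j$ with $f_j$ homogeneous of degree $j$, and let $\|\cdot\|_\infty$ denote the maximum absolute value on $\pmo^n$. For each $x\in\pmo^n$, the polynomial $s\mapsto f(sx)=\sum_js^jf_j(x)$ is bounded by $\|f\|_\infty$ on $[-1,1]$. Its coefficients are therefore $O_d(\|f\|_\infty)$ in absolute value. Hence
\[
\|f\|_\infty\le\sum_{j\le d}\|f_j\|_\infty\le O_d(\|f\|_\infty).
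\]
By Fact~\ref{fact:dec} and the previous paragraph, we can compute an upper bound on each $\|f_j\|_\infty$ that is within a factor $O(n^{d/2-1-c})$ of it. The sum of these bounds is the required approximation.
\end{proof}

\end{document}
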